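# Asymptotic completeness for the Fröhlich polaron at all energies and couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove asymptotic completeness and absence of singular continuous spectrum for the three-dimensional Fröhlich polaron, for every coupling constant, total momentum and energy. No ultraviolet, infrared or phonon-number cutoff is imposed, and nothing is assumed about embedded eigenvalues. The main new tool is a Rellich theorem for sources near several points, with constants independent of the points.

## 1. Introduction

Let $\mathfrak h=L^2(\mathbb R^3)$, with position $x$ and momentum $k=-i\nabla_x$. Let $\mathcal F$ be the bosonic Fock space over $\mathfrak h$, with number operator $N$ and momentum $P_f$. A dagger denotes the Hilbert space adjoint. The polaron Hamiltonian at total momentum $P$ is
$$H(P)=p^2+N+a(v)+a^\dagger(v),\qquad p=P-P_f,\qquad v(k)=\frac{v_0(k)}{\sqrt{k^2+\mu^2}} .$$
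We assume that $\mu\ge0$, and that $v_0$ is real and radial with a bounded holomorphic extension to a tube $|\operatorname{Im}k|<\varepsilon$. **The Fröhlich model is the case $\mu=0$, $v_0=$ const.** Screened couplings and Gaussian cutoffs are also included.

By the Lieb–Yamazaki bound [LY, GW], the interaction is infinitesimally form bounded by $p^2+N$, uniformly in $P$, and is the limit in form norm of its ultraviolet cutoffs. This defines $H(P)$. Put $E_0=\inf_P\inf\sigma(H(P))$.

### Previous results

Dereziński and Gérard [DG] proved completeness for a confined particle coupled to a massive field. For translation invariant models the following was known.

- Fröhlich, Griesemer and Schlein [FGS] treated Compton scattering at small coupling, with an infrared cutoff and an energy restriction.
- Gérard, Møller and Rasmussen [GMR] treated Nelson and polaron models truncated to at most one boson.
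- Møller and Rasmussen [MR] proved a Mourre estimate, and Dybalski and Møller [DM] proved completeness, for arbitrary coupling. These results require an ultraviolet cutoff and energies below the two-boson threshold, which for the polaron is $E_0+2$.

Higher energies are posed as an open problem in [DM], and I know of no later solution. Recent spectral results for the Fröhlich model [MS, Mi, Sc] concern energies up to $E_0+1$.

### The result

Put
$$f=\frac{v}{\langle k\rangle^{2}},\qquad \gamma(k)=\frac{\sqrt{k^2+\mu^2}}{\langle k\rangle},\qquad b(k)=a(k)+f(k),\qquad c(k)=\gamma(k)b(k).$$
We regard $b$ and $c$ as operators from $\mathcal F$ to $\mathfrak h\otimes\mathcal F$.

Call an energy **regular** if it lies in an open interval carrying finitely many (possibly no) real-analytic functions $q_\alpha>0$, with disjoint graphs and $q_\alpha'\neq0$, such that:

- **(R1)** A point $\lambda$ of the interval is an eigenvalue of $H(Q)$ exactly when $|Q|=q_\alpha(\lambda)$ for some $\alpha$.
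- **(R2)** With $\lambda_\alpha(Q)=q_\alpha^{-1}(|Q|)$, the projection $\Pi_\alpha(Q)$ onto $\ker(H(Q)-\lambda_\alpha(Q))$ has finite rank and is real-analytic on its annulus of definition.
- **(R3)** For some $\varepsilon>0$, the operators $e^{\varepsilon|x|}c\,\Pi_\alpha(Q)$ are uniformly bounded.

Let $\mathcal T\subset[E_0,\infty)$ be the set of non-regular energies. It is closed by definition. Let $\Pi_{\rm reg}(Q)$ project onto the closed span of the eigenvectors of $H(Q)$ with regular eigenvalues. These are the moving polarons, including excited and embedded ones.

The space of a polaron together with free phonons is
$$\mathcal H^{\rm as}(P)=\bigoplus_{n\ge1}\Big\{\Psi\in L^2_{\rm sym}(\mathbb R^{3n};\mathcal F):\ \Psi(k)\in\operatorname{Ran}\Pi_{\rm reg}\big(P-\textstyle\sum k_i\big)\Big\}.$$
On the $n$-th summand define
$$H^{\rm as}=H\big(P-\textstyle\sum k_i\big)+n,\qquad I\Psi=\frac1{\sqrt{n!}}\displaystyle\int a^\dagger(k_1)\cdots a^\dagger(k_n)\Psi(k)\,dk .$$
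Let $\mathcal D$ be the dense subspace spanned by the vectors $\chi(k)\Pi_\alpha(P-\sum k_i)\psi$. Here $\psi\in\mathcal F$, and $\chi\in C_c^\infty$ is symmetric and supported where all $k_i\ne0$ and $\Pi_\alpha$ is defined. Write $\mathbb N=\{1,2,\dots\}$.

**Theorem.**

1. The set $\mathcal T$ is countable. For every $P$, the eigenvalues of $H(P)$ outside $\mathcal T+\mathbb N$ have finite multiplicity and do not accumulate outside that set.
2. For every $P$, the limits $W^\pm(P)=\lim_{t\to\pm\infty}e^{itH(P)}Ie^{-itH^{\rm as}}$ exist on $\mathcal D$. They extend to isometries intertwining $H^{\rm as}$ and $H(P)$.
3. For every $P$,
$$\mathcal F=\mathcal F_{\rm pp}(H(P))\oplus\operatorname{Ran}W^\pm(P).$$
In particular, $H(P)$ has no singular continuous spectrum and the scattering operator is unitary.

Integrating over $P$ gives the result for the full Hamiltonian $H=\int^\oplus H(P)\,dP$. Let $\mathcal H_1=\int^\oplus\operatorname{Ran}\Pi_{\rm reg}(P)\,dP$. The wave operators, extended by the identity on $\mathcal H_1$, are unitary from $\mathcal H_1\otimes\mathcal F$ onto $\operatorname{Ran}1_{\mathbb R\setminus\mathcal T}(H)$. This is the orthogonal complement of the eigenvectors of $H$.

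We do not prove that $H$ itself has no eigenvectors, that is, no flat mass shell at an energy in $\mathcal T$. Non-constant boson dispersion is not treated.

### Method

Removing a phonon lowers the energy by exactly $1$, so we use induction on the energy.

Section 2 proves the Rellich theorem. Sections 3 and 4 reduce $H(P)-z$ exactly to an operator with boundedly many phonons. Section 5 shows that the eigenvalues form analytic curves, which closes the induction. Sections 6 and 7 prove limiting absorption and completeness.

The classical ideas used are the pull-through formula, Gross's dressing $a\mapsto b$, the Feshbach reduction, Combes–Thomas weights, Faddeev's method [Fa], Agmon's zero-flux argument [Ag], and the stationary method of [KK]. Proposition 2.2 is related in spirit to far field splitting [GS].

The letters $\varepsilon,\kappa$ denote small positive constants, which may be decreased. We use the *two-constants theorem* in the following form. Suppose a holomorphic function on a connected complex neighbourhood of a real-analytic manifold is bounded by $M$, and by $m\le M$ on an open real subset. Then on each compact set it is bounded by $m^\vartheta M^{1-\vartheta}$ with $\vartheta>0$. Near a point of that real subset, $\vartheta$ can be taken close to $1$.

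## 2. A Rellich theorem with several centres

**Lemma 2.1.** Let $\tau$ be a Banach space valued function, holomorphic and bounded by $1$ on a fixed neighbourhood of $S^2$ in the complex sphere. Then $\tau|_{S^2}$ has a holomorphic extension to $\{|\operatorname{Im}\xi|<\varepsilon\langle\operatorname{Re}\xi\rangle\}$ bounded by $Ce^{-|\operatorname{Re}\xi|^2/2}$. The constants depend only on the neighbourhood.

*Proof.* By analyticity, the spherical harmonic components $Y_l$ of $\tau$ are bounded by $Ce^{-\kappa l}$. Regard them as homogeneous polynomials. By Kellogg's inequality, differentiating a homogeneous polynomial of degree $l$ in a unit direction multiplies its supremum on the unit ball by at most $l$. Taylor's formula therefore gives
$$\|Y_l(\xi)\|\le Ce^{-\kappa l}(|\operatorname{Re}\xi|+|\operatorname{Im}\xi|)^l.$$
Since $se^{-(s^2-1)/2}\le1$, the series $\sum_lY_l(\xi)e^{-(l/2+1)(\xi^2-1)}$ has the required properties. ∎

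**Proposition 2.2.** Given $q,\varepsilon>0$ and $n$, there are $\kappa,C>0$ with the following property. Let $X\subset\mathbb R^3$ have between $1$ and $n$ points, let $r(y)=\operatorname{dist}(y,X)$, and let $F$ be $\kappa$-Lipschitz. If $e^{F+\varepsilon r}w\in L^2$ and $\hat w=0$ on $|\xi|=q$, then
$$\|e^F(-\Delta-q^2)^{-1}w\|\le C\|e^{F+\varepsilon r}w\|.$$
The inverse means division of the Fourier transform.

*Proof.* Take $\kappa\le\varepsilon/2$. First let $X=\{0\}$. Then $\hat w$ is holomorphic in a tube. In a thin tube, $\xi^2-q^2$ vanishes only near the real sphere, and only to first order. The quotient is therefore holomorphic, and Cauchy's estimates and Plancherel's theorem give
$$\|e^{\kappa|y|}(-\Delta-q^2)^{-1}w\|\le C\|e^{\varepsilon|y|/2}w\|.\tag{2.1}$$
This proves the case $n=1$.

We proceed by induction on $n$. Let $L=\operatorname{diam}X>0$ and $x_0\in X$. Normalize so that $F(x_0)=0$ and $\|e^{F+\varepsilon r}w\|=1$. Then $\|e^{\varepsilon r/2}w\|\le e^{\kappa L}$.

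*Clusters.* Let $0<\theta<1$. For $i=0,\dots,n$, join two points of $X$ if their distance is less than $(\theta/n)^iL/n$. Two consecutive values of $i$ give the same connected components. Hence $X$ splits into at least two clusters $X_a$, with mutual distances at least $R$ and diameters at most $\theta R$, where $R\ge(\theta/n)^{n+1}L$.

Split $w=\sum w_a$ according to the nearest cluster. Choose $x_a\in X_a$ and put
$$\tau_a(\omega)=\int e^{-iq\omega\cdot(y-x_a)}w_a(y)\,dy.$$
On a fixed complex neighbourhood of $S^2$ these functions are bounded by $M=Ce^{\kappa L+\varepsilon\theta R}$ and satisfy
$$\tau_a(\omega)=-\sum_{b\ne a}e^{-iq\omega\cdot(x_b-x_a)}\tau_b(\omega).\tag{2.2}$$

*Each $\tau_a$ is exponentially small.* Choose a unit vector $e$ with $|e\cdot(x_b-x_a)|\ge\kappa_n|x_b-x_a|$ for all $b\neq a$, and a unit vector $\omega_0\perp e$. For $\omega$ in a small fixed cap around $\omega_0$, let $\omega(t)$ be its rotation through the angle $t$ in the plane of $\omega_0$ and $e$.

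On a fixed square $|\operatorname{Re}t|,|\operatorname{Im}t|\le t_0$, the real part of $\omega'(t)\cdot(x_b-x_a)$ has constant sign and modulus at least $\kappa_nR/2$. So each term on the right of (2.2) is bounded by $Me^{-\kappa_0R|\operatorname{Im}t|}$ on either the upper or the lower half of the square.

Integrate (2.2) over $[-t_0,t_0]$ against
$$e^{-Rt^2}\,\frac{\sin(\kappa_0Rt/2)}{\pi t}.$$
For each term on the right, deform the path into its good half-square, to height $\min(t_0/2,\kappa_0/4)$. The result is $O(Me^{-\kappa_1R})$. On the left, split the sine into exponentials and deform each in its decaying direction. The result is the residue $\tau_a(\omega)$ plus $O(Me^{-\kappa_1R})$.

Thus $|\tau_a|\le CMe^{-\kappa_1R}$ on the cap. By the two-constants theorem this holds, with a smaller $\kappa_1$, on a fixed complex neighbourhood of $S^2$. Since $\kappa_1$ does not depend on $\theta$, we can fix $\theta$ so that $|\tau_a|\le Ce^{(\kappa-4\kappa_2)L}$ there, for some $\kappa_2>0$.

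*Conclusion.* Lemma 2.1 gives $\tilde w_a$ whose Fourier transform agrees with that of $w_a$ on $|\xi|=q$, with
$$\|e^{\varepsilon'|y-x_a|}\tilde w_a\|\le Ce^{(\kappa-4\kappa_2)L},\qquad 0<\varepsilon'\le\min(\varepsilon,\kappa_2).$$
Apply the induction hypothesis with exponent $\varepsilon'/2$, to $w_a-\tilde w_a$ with the set $X_a$, and to $\sum_a\tilde w_a$ with the set $\{x_0\}$. For $\kappa\le\varepsilon'/2$, all the weighted norms that occur are bounded by a constant. ∎

**Corollary 2.3.** Given $q_0,\varepsilon>0$ and $n$, there are $\kappa,C>0$ and a complex neighbourhood of $q_0$ with the following property. For every $X$ as above there is $U(y;q)$, holomorphic in $q$, with
$$(-\Delta-q^2)U=\delta_0,\qquad |U(y;q)|\le C|y|^{-1}e^{\varepsilon r(y)-\kappa|y|}.$$

*Proof.* We may add $0$ to $X$. For $\varphi\in C_c^\infty$, Proposition 2.2 and interior regularity give
$$|\varphi(0)|\le C\|e^{\varepsilon r-\kappa|y|}(-\Delta-q_0^2)\varphi\|.$$
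The Hahn–Banach theorem yields a fundamental solution $U$ with $\|e^{-\varepsilon r+\kappa|y|}U\|\le C$. Interior estimates give the pointwise bound at $q_0$.

Put $U_0=U-\cos(q_0|y|)/(4\pi|y|)$. This function is bounded by $Ce^{\varepsilon|y|}$, and $e^{q_0t}U_0(y)$ is harmonic on $\mathbb R^4$. Hence $U_0$ is entire of exponential type, uniformly in $X$.

For $s=q/q_0$ define
$$U(y;q)=\frac{\cos(q|y|)}{4\pi|y|}+sU_0(sy).$$
For real $s$ near $1$ this equals $sU(sy)$, so it obeys the desired bound with $\kappa/2$. For complex $s$ near $1$ it is bounded by $C|y|^{-1}e^{C|y|}$. The two-constants theorem in $s$ gives the desired bound with $\kappa/4$ on a smaller neighbourhood. ∎

We now transfer this to the phonon space. The multiplier $\gamma^{-1}$ contains the infrared singularity of $v$.

**Proposition 2.4.** On $\mathfrak h^{\otimes n}$ put $Q=P-\sum k_i$ and $V_i=\gamma_i(k_i)^{-1}e^{-\varepsilon|x_i|}$, where each $\gamma_i$ is $\gamma$ or $1$. There are operators $\Lambda_i(P,q)$, bounded and holomorphic for $P$ in a tube and $q$ near $q_0>0$, with the following property. If $P,q$ are real, $w=\sum V_i\zeta_i$, and
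$$\liminf_{\eta\downarrow0}\ \eta\,\|(Q^2-q^2-i\eta)^{-1}w\|^2=0,\tag{2.3}$$
then $w=(Q^2-q^2)\sum\Lambda_i\zeta_i$.

If $\gamma_1=1$, then $e^{F(x_1)}\Lambda_ie^{-F(x_1)}$ is bounded uniformly over $\kappa$-Lipschitz functions $F$.

*Proof.* Conjugate by $\gamma_1\otimes\dots\otimes\gamma_n$. The $j$-th factor becomes $\mathfrak h_j=\gamma_j\mathfrak h$, which up to equivalence of norms is $L^2$ or $L^2\cap\dot H^{-1}$. The source becomes $\tilde w=\sum e^{-\varepsilon|x_i|}\tilde\zeta_i$, where $\tilde\zeta_i\in L^2\otimes\bigotimes_{j\ne i}\mathfrak h_j$.

For almost every $x\in\mathbb R^{3n}$, the function
$$w_x(y)=e^{iP\cdot y}\tilde w(x_1-y,\dots,x_n-y)$$
lies in $e^{-\varepsilon|y|}L^2$, and $Q$ acts on it as $-i\nabla_y$. By (2.3) and Fatou's lemma, $\hat w_x$ vanishes on $|\xi|=q$ for almost every $x$. By (2.1), $(-\Delta-q^2)^{-1}w_x$ then decays at a fixed exponential rate.

Its value $\tilde\varphi(x)$ at $y=0$ therefore equals $\int Uw_x$, for any fundamental solution $U$ with a sufficiently small growth rate $\varepsilon_1\le\varepsilon/2$. We choose $U$ depending on $x$.

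Take a partition $\sum\chi_a^2=1$ of $\mathbb R^3$ with bounded overlap, such that $\chi_a$ is supported in $|x-y_a|\le\theta\langle y_a\rangle$ and $|\nabla\chi_a|\le C_\theta/\langle x\rangle$. For $\mathbf a=(a_1,\dots,a_n)$, let $U_{\mathbf a}$ be given by Corollary 2.3 for the set $\{y_{a_1},\dots,y_{a_n}\}$ and the exponent $\varepsilon_1$. Then
$$\tilde\varphi(x)=\int\sum_{\mathbf a}U_{\mathbf a}(y;q)\prod_j\chi_{a_j}(x_j)^2\;w_x(y)\,dy .$$
The contribution of $\tilde\zeta_i$ to this formula defines $\Lambda_i$. It remains to bound it.

For small $\theta$ and $x_i\in\operatorname{supp}\chi_{a_i}$,
$$|U_{\mathbf a}(y;q)|\,e^{-\varepsilon|x_i-y|}\le C|y|^{-1}e^{-\kappa'(|y|+|x_i|)}.$$
In the $i$-th variable, multiplication by $e^{-\kappa'|x_i|}$ maps $L^2$ boundedly into $\mathfrak h_i$. In the other variables, the maps $g\mapsto(\chi_ag)_a$ and $(g_a)\mapsto\sum\chi_ag_a$ are bounded between $\mathfrak h_j$ and $\ell^2(\mathfrak h_j)$. This is clear for $L^2$. For $\dot H^1$ it follows from Hardy's inequality, and for $\dot H^{-1}$ by duality.

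The integrand therefore has operator norm at most $C|y|^{-1}e^{(|\operatorname{Im}P|-\kappa')|y|}$. Conjugation by $e^{F(x_1)}$ costs a further factor $e^{\kappa|y|}$. Both bounds are integrable. ∎

## 3. Local families of operators

Since $f\in\mathfrak h$, the operators $b(k)$ are obtained from $a(k)$ by a Weyl transformation. From now on, phonons are counted by $b^\dagger b$. Its powers have the same domains as those of $N$.

Put $V=\gamma^{-1}e^{-\varepsilon|x|}$. The functions $e^{-\varepsilon|x|}\zeta$ are smooth in momentum space, and $\gamma^{-1}$ has at worst a $|k|^{-1}$ singularity. Hence
$$\|\langle x\rangle^\sigma V\zeta\|\le C\|\zeta\|\quad\text{for }\sigma<\tfrac12,\ \text{ and for }\sigma<\tfrac32\text{ if }e^{-\varepsilon|x|}\zeta\text{ vanishes at }k=0.\tag{3.1}$$

Fix $E\in\mathbb R$. From now on, an operator function of $(P,z)$ is called *holomorphic* if it is bounded and holomorphic on some set $\{|\operatorname{Im}P|<\varepsilon,\ |z-E|<\varepsilon\}$. We write $T^*(P,z)=T(\bar P,\bar z)^\dagger$.

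A bounded set of vectors in $\mathfrak h\otimes\mathcal X$, or of operators into this space, is *tight* if $(1-\pi)\otimes1$ sends it to zero uniformly in norm as finite-rank projections $\pi$ increase to $1$. For operator functions, uniformity refers to real $P$ and $z$ near $E$.

Let $j_R=1-\chi(k/R)\chi(x/R)$, where $\chi\in C_c^\infty$ equals $1$ near $0$.

**Lemma 3.1.** Let $T(Q)$ be a bounded operator function.

(a) If $T$ is uniformly norm continuous, then $T(P-k)$ preserves tightness, and $\|[T(P-k),j_R]\|\to0$ uniformly in $P$.

(b) If $T$ is holomorphic, $Q=P-\sum k_i$, and $F(x_1,\dots,x_n)$ is $\kappa$-Lipschitz with $\kappa$ small, then $\|e^FT(Q)e^{-F}-T(Q)\|\le C\kappa$. Moreover $T(Q)$ preserves polynomial weights.

*Proof.* (a) For tightness, approximate $T$ by step functions on bounded sets of $k$. For the commutator, approximate $T$ by smooth functions with bounded derivatives.

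(b) Fix the differences $x_i-x_1$. By holomorphy, the blocks of $T(Q)$ between unit cubes in $x_1$ decay exponentially with their distance. Apply Schur's test. ∎

A *tower* is a sequence of Hilbert spaces $\mathcal X_\ell$, $\ell\ge0$, with closed operators $b:\mathcal X_\ell\to\mathfrak h\otimes\mathcal X_{\ell+1}$. The *level* $\ell$ counts removed phonons. We use two towers.

- The physical tower has $\mathcal X_\ell=\mathcal F$.
- The channel tower is
$$\mathcal K_\ell=\bigoplus_{j=\ell}^{\ell_*}\mathfrak e_j\otimes\mathfrak h^{\otimes_s(j-\ell)},$$
where the $\mathfrak e_j$ are finite-dimensional and $b$ is the usual annihilation operator.

Let $\pi_j$ project onto the summand of $\mathcal K_\ell$ with *index* $j$. The zero-phonon part of $\mathcal K_\ell$ is thus $\mathfrak e_\ell$. A bounded set in $\mathcal K_\ell$ is precompact if its image under $b$ is tight. A bounded sequence $\varphi_\nu$ is *evanescent* if $(\tau\otimes1)b\varphi_\nu\to0$ for every compact operator $\tau$.

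For a family $T_\ell(P,z):\mathcal X_\ell\to\mathcal Y_\ell$, put $c=\gamma b$ and
$$T^{(j)}_\ell=T_{\ell+j}(P-k_1-\dots-k_j,z),\qquad \delta T=cT-T^{(1)}c .$$
Then $\delta T$ maps into the tower $\mathfrak h\otimes\mathcal Y_{\ell+1}$, with $b$ acting on the second factor, so $\delta$ can be iterated. Call $T$ **local** if both $T$ and $T^*$ satisfy:

- **(L1)** For every $j\ge0$, $\delta^jT$ preserves the domain of $b$, and $e^{\varepsilon(|x_1|+\dots+|x_j|)}\delta^jT$ is holomorphic for some $\varepsilon>0$.
- **(L2)** The operator $\gamma^{-1}\delta T=bT-T^{(1)}b$ is tight.

Constants may depend on $\ell$ and $j$. The conditions at level $\ell$ involve only levels $\ge\ell$.

Write $\partial T=\delta T|_{k=0}:\mathcal X_\ell\to\mathcal Y_{\ell+1}$. We have
$$\delta(T'T)=\delta T'\,T+T'^{(1)}\delta T,\qquad\partial(T'T)=\partial T'\,T+T'\partial T.\tag{3.2}$$

**Lemma 3.2.**

(a) Sums and products of local families are local. If $T$ is local and each $T_\ell(P,E)$, $\ell\ge\ell_0$, is invertible uniformly in real $P$, then $T^{-1}$ is local at these levels.

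(b) For large $C_0$, the family $S_\ell(P)=(H(P)+\ell+C_0)^{-1}$ is local and $\partial S=0$. It is holomorphic as a map from $D(N^{j/2})$ to $D(N^{(j+1)/2})$.

*Proof.* (a) Products are covered by (3.2) and Lemma 3.1. The inverse is holomorphic by perturbation. To see that it preserves $D(b)$, expand it in a Neumann series in $G=1-\theta T^*T$, with $\theta>0$ small. By (3.2), $\|\gamma^{-1}\delta(G^m)\|$ decays geometrically, and $b$ is closed. Now iterate the identity $\delta(T^{-1})=-(T^{-1})^{(1)}\delta T\,T^{-1}$.

(b) The form bound shows that $S$, $pS$ and $bS$ are holomorphic. The pull-through formula $a(k)H(P)=(H(P-k)+1)a(k)+v(k)$ becomes
$$b(k)H(P)=(H(P-k)+1)b(k)+2f(k)\,k\cdot p .$$
Also $b(k)p=(p-k)b(k)+kf(k)$. Using these identities with an ultraviolet cutoff and then removing it gives
$$\delta S=-2\gamma f\,S^{(1)}k\cdot pS,\qquad \delta(pS)=\gamma f\,kS-2\gamma f\,(pS)^{(1)}k\cdot pS .$$
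The function $\gamma fk=kv_0(k)\langle k\rangle^{-3}$ is holomorphic and $O(\langle k\rangle^{-2})$ in a tube, and vanishes at $0$. Iteration and the Paley–Wiener theorem give (L1), and Lemma 3.1 gives (L2).

Finally, $b^{j+1}S$ equals $(bS)^{(j)}b^j$ plus bounded operators applied to $b^i$ with $i\le j$. ∎

A *kernel at level $j$* is an operator function $\beta:\mathcal K_j\to\mathcal Y_j$ that satisfies the locality conditions at level $j$ when extended by zero to levels $>j$. When $\mathcal Y$ is the physical tower, we use only kernels whose range has bounded phonon number. The *lift* $[\beta]$ is the family that vanishes at levels $>j$ and equals
$$\frac1{n!}\int b^\dagger(k_1)\cdots b^\dagger(k_n)\,\beta\big(P-\textstyle\sum k_i,z\big)\,b(k_n)\cdots b(k_1)\,dk$$
at level $j-n$. It describes $\beta$ acting in the presence of $n$ spectator phonons. The commutation relations give $\delta[\beta]=[c\beta]$, so lifts are local.

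**Lemma 3.3.** Let $T:\mathcal K\to\mathcal K$ be local, and suppose $T,T^\dagger\to0$ strongly as $|P|\to\infty$. Then $T=\sum_j[\beta_j]$ for unique kernels $\beta_j$. The block of $\beta_j$ that takes $n$ phonons to $m$ phonons has the form
$$\beta=V^{\otimes m}\tilde\beta\,(V^\dagger)^{\otimes n},$$
where $\tilde\beta$ is holomorphic, compact, and tends to zero in norm as $|P|\to\infty$.

*Proof.* The operator $T_{\ell_*}$ is a kernel. Subtract its lift and continue with decreasing $\ell$.

By (L2), each block is uniformly approximated by compressions to finite-dimensional subspaces. It is therefore compact and tends to zero in norm. Its lift tends to zero strongly, as does the adjoint, so the procedure can continue.

By (L1), $\gamma^{\otimes m}\beta\gamma^{\otimes n}$ is holomorphic with exponential weights on either side. By interpolation it is holomorphic with half these weights on both sides. Halving the exponent again preserves compactness and decay. ∎

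## 4. Reduction to boundedly many phonons

In Sections 4–6 we assume
$$E\notin\mathcal T+\mathbb N.\tag{A}$$
Choose $\ell_*\ge0$ with $E-j<E_0$ for all $j>\ell_*$. Put
$$\hat H_\ell=(H(P)+\ell-z)S_\ell=1-(z+C_0)S_\ell .$$

For $j\ge1$, the *shells of level $j$* are those of the regular energy $E-j$. For such a shell put
$$\Delta_\alpha(Q,z)=Q^2-q_\alpha(z-j)^2 .$$
"On shell" means that $(Q,z)$ is real and some $\Delta_\alpha$ of the given level vanishes. There we write $\Pi=\Pi_\alpha(Q)$.

### The channel map

Call a vector *neutral* if it is a finite-phonon vector built algebraically from the functions $\gamma^{-1}k^{\mathbf n}e^{-k^2}$ with $|\mathbf n|\ge1$. Neutral vectors are dense in $\mathcal F$ and are annihilated by $c(0)$.

For $j\geq1$, choose a finite-dimensional space $\mathfrak e_j$ of neutral vectors such that projection onto $\mathfrak e_j$ is injective on $\operatorname{Ran}\Pi$ on shell. This is possible because the shells are compact. The space $\mathfrak e_0$ is chosen in Lemma 4.1. Let $\iota_j(Q)$ be $e^{-Q^2}$ times the inclusion $\mathfrak e_j\to\mathcal F$.

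We construct a local family $J=\sum_{j=0}^{\ell_*}[\iota_j\theta_j]:\mathcal K\to\mathcal F$ by descending induction. Let $j\geq1$, and let $J'=\sum_{i>j}[\iota_i\theta_i]$, taken at level $j$. Its range has phonon number at most some $n_j$. On shell put
$$\varpi=\iota_j^\dagger(\Pi\iota_j\iota_j^\dagger\Pi)^{-1}\Pi\,1_{b^\dagger b\le n_j},$$
where the inverse is taken on $\operatorname{Ran}\Pi$.

By (R2), $\varpi^*$ is analytic in $z$ and $Q/|Q|$. By (R3) and the two-constants theorem, applied to each $1_{i\le|x|<i+1}c\varpi^*$, so is $e^{\varepsilon|x|}c\varpi^*$. Apply Lemma 2.1 on each shell, and combine the results using the factors $\prod_{\alpha'\ne\alpha}\Delta_{\alpha'}/(q_\alpha^2-q_{\alpha'}^2)$. This extends $\varpi$ holomorphically, with the same weighted bound and with decay as $|Q|\to\infty$. Since the phonon number is bounded, the corresponding bounds for all $c^m\varpi^*$ follow by symmetry.

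Set $\theta_j=\pi_j-\varpi J'$ for $j\ge1$, and $\theta_0=\pi_0$. Each $\iota_j\theta_j$ is a kernel. Condition (L1) follows from the bounds just proved. Condition (L2) holds because $\iota_j\theta_j$ has finite rank, is continuous, and vanishes at infinity.

On shell we have $\Pi\iota_j\varpi J'=\Pi J'$, and hence $\Pi J_j=\Pi\iota_j\pi_j$. Thus
$$\partial J=0,\qquad J_j^\dagger\psi=\iota_j^\dagger\psi\in\mathfrak e_j\quad\text{on shell, for }\psi\in\operatorname{Ran}\Pi,\ j\ge1.\tag{4.1}$$
Also $J,J^\dagger\to0$ strongly as $|P|\to\infty$.

**Lemma 4.1.** For a suitable finite-dimensional space $\mathfrak e_0$ of neutral vectors, the family $A=(\hat H-iJJ^*)^{-1}$ exists and is local.

*Proof.* At levels $\ell>\ell_*$ we have $J=0$, and $\hat H(P,E)$ is uniformly positive. Assume the claim at levels $>\ell$, and set $z=E$.

Let $T=\hat H\mp iJJ^\dagger$, and suppose that $T(P_\nu)u_\nu\to0$ with $\|u_\nu\|=1$. Taking imaginary parts gives $J^\dagger u_\nu\to0$, and then $\hat Hu_\nu\to0$. We may therefore replace $u_\nu$ by $(E+C_0)Su_\nu$, so that $bu_\nu$ and $pu_\nu$ are bounded. Now
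$$bu_\nu=(T^{-1})^{(1)}bTu_\nu-(T^{-1})^{(1)}\gamma^{-1}\delta T\,u_\nu .$$
The second term is tight. The first tends to zero after multiplication by $(b^\dagger b+1)^{-1/2}$, because $(T^{-1})^\dagger$ preserves $D(b)$ at level $\ell+1$. Hence $(u_\nu)$ is precompact. Since $pu_\nu$ is bounded, so is $P_\nu$.

A limit point $u$ satisfies $\hat Hu=0$ and $J^\dagger u=0$. For $\ell\ge1$ this contradicts (4.1) and the choice of $\mathfrak e_\ell$.

For $\ell=0$, first run the argument with $\mathfrak e_0=0$. It shows that the set of pairs $(P,u)$ with $\|u\|=1$ and $\hat Hu=J^\dagger u=0$ is compact. Choose $\mathfrak e_0$ orthogonal to none of these $u$. The same contradiction then results.

Thus $T$ and $T^\dagger$ are uniformly bounded below, and Lemma 3.2 applies. ∎

### The Feshbach operator

Put $F=1+iJ^*AJ$. Direct calculation gives
$$JF=\hat HAJ,\qquad FJ^*=J^*A\hat H,\qquad \operatorname{Re}F=F^\dagger F\ \text{ for real }(P,z).\tag{4.2}$$
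The same identities hold with $F^*,A^*$ in place of $F,A$. For real $(P,z)$ it follows that $J^\dagger$ maps $\ker\hat H$ bijectively onto $\ker F=\ker F^\dagger$, with inverse $-iAJ$.

Define matrices $d_j=\pi_jF_j\pi_j$ on $\mathfrak e_j$ for $j\ge1$, and put $d_0=1$. Let $d$ be the family that acts on index $j$ as $d_j(Q,z)$, where $Q=P-\sum k_i$. Then $\delta d=0$. By (4.1) and the last identity in (4.2),
$$\ker d_j=\ker d_j^\dagger=\ker F_j\qquad(j\ge1,\ (Q,z)\text{ real}).$$

**Lemma 4.2.** We have $d_j^{-1}=r_0+\sum_\alpha r_\alpha/\Delta_\alpha$ with holomorphic matrices $r_0,r_\alpha$.

*Proof.* The matrix $d_j(Q,E)$ is invertible off the shells and tends to $1$ at infinity. Near a point of a shell, form the Schur complement on the kernel of $d_j$ at that point. The kernel has constant dimension along the shell, so the complement vanishes there. It thus equals $\Delta_\alpha s$ with $s$ holomorphic.

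At the given point, $s$ is a nonzero multiple of the radial derivative of $d_j$, compressed to the kernel. Differentiate the second identity of (4.2) radially. For $\psi,\psi'\in\operatorname{Ran}\Pi$ we get
$$\Big\langle J^\dagger\psi',\frac{dF}{d|Q|}J^\dagger\psi\Big\rangle=i\Big\langle\psi',\frac{d\hat H}{d|Q|}\psi\Big\rangle=\frac{i}{E+C_0}\frac{d\lambda_\alpha}{d|Q|}\langle\psi',\psi\rangle .$$
So $s$ is invertible. Hence $d_j^{-1}\prod_\alpha\big(\Delta_\alpha/(Q^2+1)\big)$ is holomorphic, and partial fractions finish the proof. ∎

On its shell, $r_\alpha$ satisfies $d_jr_\alpha=r_\alpha d_j=0$. This gives a **division rule**. If a holomorphic $\beta$ vanishes on $\ker d_j$ on shell, then $\beta d_j^{-1}$ is holomorphic. If the range of $\beta$ is orthogonal to $\ker d_j$ on shell, then $d_j^{-1}\beta$ is holomorphic.

**Proposition 4.3.** There are local families $X,Y$ with local inverses such that
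$$D:=XFY=d+B,\qquad B=\sum_j[\beta_j],$$
with kernels as in Lemma 3.3, and:

1. For $j\ge1$, all blocks of $\beta_j$ have $m,n\ge1$.
2. For a block $\beta$ of $\beta_j$ with $m=1$, the operator $d_{j+1}^{-1}c(0)\beta$ is holomorphic, also after removal of the factor $(V^\dagger)^{\otimes n}$. The same holds for $D^*$.
3. For real $(P,z)$ and $\ell\ge1$, we have $\ker D_\ell=\ker d_\ell\subset\mathfrak e_\ell$. The local family $\Omega=-iAJY$ maps $\ker D_\ell$ bijectively onto $\ker\hat H_\ell$ for every $\ell$.
4. All blocks of $(X^*)^{-1}Y-1$ have $n\ge1$.

Moreover $D,D^\dagger\to1$ strongly as $|P|\to\infty$.

*Proof.* For $j=\ell_*,\dots,1$ in turn, replace the current family $F'$ by $(1-[x_j])F'(1-[y_j])$, where
$$x_j=(1-\pi_j)F'_j\pi_j\,d_j^{-1},\qquad y_j=d_j^{-1}\,\pi_jF'_j(1-\pi_j).$$
These are kernels by the division rule. The step removes the off-diagonal blocks of $\mathfrak e_j$ at level $j$ and leaves the levels $>j$ unchanged.

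The lift $[x_j]$ maps index $j$ to larger indices, and $[y_j]$ maps larger indices to $j$. Both therefore have square zero. They do not alter $d_i$ for $i<j$, nor the left and right null vectors in $\mathfrak e_i$. So the procedure can continue. This proves everything except (2).

The operators $c(0)\beta$ in (2) are the blocks of $\pi_{j+1}\partial D_j$. By the division rule, it suffices to show that $e^\dagger\partial D_j=0$ for $e=J^\dagger\psi\in\ker d_{j+1}$ on shell.

Since $\partial J=\partial\hat H=0$, (4.2) gives $J\partial F=\hat H\partial(AJ)$. Hence $e^\dagger\partial F=0$. At level $j+1$ we also have $e^\dagger X=e^\dagger$ and $e^\dagger F=0$. Therefore
$$e^\dagger\partial D=e^\dagger\partial X\,X^{-1}D .$$
The family $X-1$ strictly raises the index and vanishes on index $0$. So $e^\dagger\partial X=e^\dagger\partial X\,\pi_j$, and this is zero if $j=0$.

If $j\ge1$, then $\pi_jX^{-1}D=d_j\pi_j$ at level $j$, so $e^\dagger\partial D=e^\dagger\partial D\,\pi_j$. But $\partial D\,\pi_j=0$, because $D$ preserves the zero-phonon space $\mathfrak e_j$.

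The same argument applies to $D^*=Y^*F^*X^*$. ∎

## 5. The eigenvalues

Let $\mathbf V=b^\dagger(V\otimes1):\mathfrak h\otimes\mathcal K_{\ell+1}\to\mathcal K_\ell$. At level $0$, add to $\mathbf V$ the identity on $\mathfrak e_0$ as a direct summand. Removing one factor $V$ from each block with $m\ge1$ gives
$$B=\mathbf VM_1,$$
with $M_1$ holomorphic. By Lemma 3.3 and Proposition 4.3(1), $M_1$ sends evanescent sequences to zero, uniformly in $P$. At level $0$ this requires in addition that the $\mathfrak e_0$ component tends to zero.

**Lemma 5.1.** Let $\varphi_\nu$ be bounded, with $D_\ell(P_\nu,E)\varphi_\nu\to0$. If $\ell=0$, assume also that $\varphi_\nu\rightharpoonup0$ or $|P_\nu|\to\infty$. Then $M_1\varphi_\nu\to0$. Consequently, for $\ell\ge1$, $z=E$ and every $\theta>0$,
$$\|M_1\varphi\|\le\theta\|\varphi\|+C_\theta\|D\varphi\|\quad\text{uniformly in }P.\tag{5.1}$$

*Proof.* Let $\tau$ be positive, compact and injective on $\mathfrak h$, and let $N_\tau=d\Gamma(\tau)$. We show by descending induction on $\ell$ that $N_\tau\varphi_\nu\to0$. This implies that $\varphi_\nu$ is evanescent.

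The induction hypothesis gives (5.1) at level $\ell+1$ with $N_\tau$ in place of $M_1$. By (L2) and Lemma 3.1,
$$\lim_{R\to\infty}\limsup_\nu\|D^{(1)}j_Rb\varphi_\nu\|=0.$$
The same limit therefore holds with $N_\tau^{(1)}$ in place of $D^{(1)}$. Since $bN_\tau=(N_\tau^{(1)}+\tau\otimes1)b$, the sequence $N_\tau\varphi_\nu$ is precompact.

Pass to a subsequence with $\varphi_\nu\rightharpoonup\varphi$ and $P_\nu\to P\in\mathbb R^3\cup\{\infty\}$. Then $D(P)\varphi=0$, where $D(\infty)=1$. If $\ell\ge1$, then $\varphi\in\mathfrak e_\ell$. If $\ell=0$, then $\varphi=0$. In both cases $N_\tau\varphi_\nu\to N_\tau\varphi=0$. ∎

Combine Lemma 4.2 with Proposition 2.4, moving $r_\alpha$ through $V_i$ by Lemma 3.1(b). At level $0$ this gives a holomorphic operator $\Lambda(P,z)$ such that, for real $(P,z)$,
$$\varphi\in\mathcal K_0,\quad d\varphi=\mathbf V\zeta\quad\Longrightarrow\quad\varphi=\Lambda\zeta.\tag{5.2}$$
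Condition (2.3) holds for each $r_\alpha\mathbf V\zeta$, because $\varphi$ is square integrable and the shells of one level are disjoint.

**Proposition 5.2.** Under (A), all $\lambda\ne E$ sufficiently near $E$ are regular. For each $P$, the eigenvalues of $H(P)$ near $E$ are finite in number and multiplicity.

*Proof.* *Large momenta.* For real $\lambda$ near $E$ and $\varphi\in\ker D_0(P,\lambda)$, (5.2) gives $\|\varphi\|\le C\|M_1\varphi\|$. By Lemma 5.1, there are no eigenvalues near $E$ when $|P|$ is large.

*Exponential decay.* For such a $\varphi$, put $U=c\varphi$. Then
$$d^{(1)}U=-\mathbf VM_1^{(1)}U-\delta B\,\varphi .$$
Let $\rho=\exp(\kappa\min(|x_1|,R))$, where $x_1$ is the variable produced by $c$. Apply Proposition 2.4 with $\gamma_1=1$, and use (L1) for $\delta B$. This gives
$$\|\rho U\|\le C\|\varphi\|+C\|\rho M_1^{(1)}U\| .$$
By Lemma 3.1(b),
$$\|D^{(1)}\rho U\|\le C\|\varphi\|+C\kappa\|\rho U\|.$$
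Commuting $\rho$ through $M_1^{(1)}$ and using (5.1), we obtain
$$\|\rho U\|\le C_\theta\|\varphi\|+\big(C\theta+C_\theta(\kappa+|\lambda-E|)\big)\|\rho U\|.$$
Choose first $\theta$ small, then $\kappa$ and $|\lambda-E|$ small, and let $R\to\infty$. We get $\|e^{\kappa|x|}c\varphi\|\le C\|\varphi\|$.

The corresponding eigenvector $\psi=\Omega\varphi$ satisfies $c\psi=\Omega^{(1)}c\varphi+\delta\Omega\,\varphi$ and $\varphi=Y^{-1}J^\dagger\psi$. This proves the bound in (R3), uniformly for all eigenvalues near $E$.

*Analyticity.* Define the holomorphic family
$$\mathcal L(P,z)\zeta=(\zeta+M_1\Lambda\zeta,\ d\Lambda\zeta-\mathbf V\zeta).$$
For real $(P,z)$, (5.2) shows that $\Lambda$ maps $\ker\mathcal L$ bijectively onto $\ker D_0$, with inverse $-M_1$.

Suppose that $\zeta_\nu\rightharpoonup0$ and $\mathcal L(P,E)\zeta_\nu\to0$. Then $D\Lambda\zeta_\nu\to0$. Lemma 5.1 gives $M_1\Lambda\zeta_\nu\to0$, and hence $\zeta_\nu\to0$. Thus $\mathcal L(P,E)$ has closed range and finite-dimensional kernel.

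Near each point $(P,E)$, the family $\mathcal L^\dagger\mathcal L$ is therefore real-analytic, self-adjoint and Fredholm. A Schur complement reduces it to a finite analytic matrix. Fix a unit vector $\omega$. It follows that the sets
$$\mathcal Z_m=\{(q,\lambda):\dim\ker(H(q\omega)-\lambda)\ge m\},\qquad m\geq1,$$
are real-analytic near the line $\lambda=E$. They contain no segment on which $q$ is constant, since $H(q\omega)$ has only countably many eigenvalues. This proves the second assertion.

Apply Weierstrass preparation and Puiseux's theorem near the compact range of $q$ that remains. For small $|\lambda-E|>0$, on either side of $E$, the set $\mathcal Z_1$ consists of finitely many disjoint analytic graphs $q=q_\alpha(\lambda)$, each of constant multiplicity. None of the functions $q_\alpha$ is constant. After shrinking the interval, $q_\alpha$ and $q'_\alpha$ therefore have no zeros.

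Rotation invariance now gives (R1). On the manifold $\{(Q,\lambda_\alpha(Q))\}$, the kernel of $\mathcal L^\dagger\mathcal L$ has constant dimension and so varies analytically. Applying $\Omega\Lambda$ gives (R2). ∎

**Proof of part 1 of the Theorem.** By Proposition 5.2, every point of $\mathcal T\setminus(\mathcal T+\mathbb N)$ is isolated in $\mathcal T$. Since $\mathcal T\subset[E_0,\infty)$, induction on $n$ shows that $\mathcal T\cap(-\infty,E_0+n)$ is countable. The statement about eigenvalues is also contained in Proposition 5.2. ∎

## 6. Limiting absorption

On $\mathcal K_\ell$ put
$$G=d\Gamma(\langle x\rangle^{-3/4}),\qquad Z=\begin{pmatrix}G\\ d\end{pmatrix},\qquad Z'=\begin{pmatrix}G& d\end{pmatrix}.$$
The next lemma shows that $B$ is of short range, despite the singularity of $v$ at $k=0$.

**Lemma 6.1.** We have $B=Z'MZ$ and $B=\mathbf VM_2Z$, with $M$ and $M_2$ holomorphic. Each entry of $M$ is a finite sum of operators $G^{-s}[\beta]G^{-s'}$. Here $s=1$ in the first row and $s=0$ in the second, and likewise $s'$ for the columns. The operators $G^{-s}\beta G^{-s'}$ are holomorphic, compact, and tend to zero in norm as $|P|\to\infty$. Each $\beta$ has the phonon numbers $m,n$ of a block of $B$.

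*Proof.* Consider the output side of a block of $B$.

If $m=0$, the level is $0$ and we factor out $d_0=1$. If $m\ge2$, we use $G^{-1}\le\langle x_1\rangle^{3/8}\langle x_2\rangle^{3/8}$ and (3.1).

If $m=1$, subtract $g\otimes c(0)\beta$, where $g=\gamma^{-1}e^{-k^2}$. By (3.1), the difference admits the weight $\langle x\rangle^{3/4}$. By Proposition 4.3(2), $c(0)\beta=d_{j+1}(P)\beta'$ with $\beta'$ holomorphic. Now write
$$g(k)d_{j+1}(P)=d_{j+1}(P-k)g(k)+\big(d_{j+1}(P)-d_{j+1}(P-k)\big)g(k).\tag{6.1}$$
The first term has the left factor $d$. The second gains a zero at $k=0$, and so admits the weight $\langle x\rangle^{3/4}$.

The input side is treated in the same way. Treating only the input side gives $M_2$.

The two sides can be treated simultaneously, except for one term with $m=n=1$. It has the form $g(k)\,\mathsf m(P)\,g(k')$, where $\mathsf m=d_{j+1}\mathsf m_1=\mathsf m_2d_{j+1}$ with $\mathsf m_1,\mathsf m_2$ holomorphic.

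Decompose $g=\sum_{i\ge0}g_i$ smoothly, with $g_i$ supported in $|k|\asymp2^{-i}$ for $i\geq1$. Then
$$\|g_i\|\le C2^{-i/2},\qquad\|\langle x\rangle^{3/4}g_i\|\le C2^{i/4},$$
$$\big\|\langle x\rangle^{3/4}\big(d_{j+1}(P)-d_{j+1}(P-k)\big)g_i\big\|\le C2^{-3i/4}.$$
In the term $g_i(k)\,\mathsf m\,g_{i'}(k')$, apply (6.1) on the output side if $i\ge i'$, and on the input side otherwise. The resulting series converge in norm, because $\sum_{i\ge i'}2^{-i/2}2^{i'/4}<\infty$. ∎

For real $P$ and $\eta=|\operatorname{Im}z|>0$, put
$$\mathcal R=d^{-1},\qquad K=Z\mathcal RZ'=\begin{pmatrix}G\mathcal RG&G\\ G&d\end{pmatrix}.$$

We use the Agmon–Hörmander estimate: for $\sigma>\frac12$ and non-real $\zeta$ near a positive number,
$$\sup_{a,a'\in\mathbb R^3}\|\langle y-a\rangle^{-\sigma}(-\Delta-\zeta)^{-1}\langle y-a'\rangle^{-\sigma}\|\le C.\tag{6.2}$$
See [AH], and [BS] for the translation invariant formulation. The bound is uniform in $a,a'$ because, after a partition in momentum space, the singular part of the resolvent maps $L^1(\mathbb R;L^2)$ to $L^\infty(\mathbb R;L^2)$.

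Multiply the kernel of $(-\Delta-\zeta)^{-1}$ by $\chi((y-y')/L)$. This preserves (6.2), since the result is an average of conjugates of the resolvent by plane waves. For $\sigma=\frac34$ it changes the operator in (6.2) by $O(L^{-1/32})$. Indeed, cutting both weights at radius $L^{1/4}$ has this cost, and the remaining difference has Hilbert–Schmidt norm $O(L^{-1/4})$. On each half-plane, the truncated symbol is Lipschitz in momentum and in $\zeta$, with constant $O(L^3)$.

Apply these facts with the differences $x_i-x_1$ fixed, and use Lemma 4.2. We obtain three conclusions.

- $K$ is bounded and uniformly Hölder continuous in $(P,z)$, up to the real axis from either side.
- Between the weights $G$, the operator $\mathcal R$ is a uniform limit of bounded, uniformly continuous functions of $Q$.
- $\|\mathcal R\|\le C/\eta$ and $\|\mathcal RG\|\le C\eta^{-1/2}$.

**Proposition 6.2.** Let $z=E\pm i0$. For $\ell\ge1$, the operator $1+KM$ is bounded below, uniformly in $P$. For $\ell=0$, it is bounded below at every $P$ for which $E$ is not an eigenvalue of $H(P)$.

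*Proof.* We use descending induction on $\ell$ and treat the upper sign.

*Step 1: compactness.* Suppose that $\|\xi_\nu\|=1$ and $(1+KM)(P_\nu,z_\nu)\xi_\nu\to0$. By continuity we may take $z_\nu\to E$ with $\operatorname{Im}z_\nu>0$. We may also assume $P_\nu\to P\in\mathbb R^3\cup\{\infty\}$, with $P_\nu=P$ if $\ell=0$.

Put $\varphi_\nu=-\mathcal RZ'M\xi_\nu$. Then $Z\varphi_\nu=\xi_\nu+o(1)$ and $Z(1+\mathcal RB)\varphi_\nu\to0$. Since $\|Z^{(1)}b\varphi\|\le C\|Z\varphi\|$, applying $b$ gives
$$(1+KM)^{(1)}Z^{(1)}b\varphi_\nu=-Z^{(1)}\mathcal R^{(1)}\gamma^{-1}\delta B\,\varphi_\nu+o(1).\tag{6.3}$$

Each $\beta$ in Lemma 6.1 can be approximated, in its weighted norm and uniformly in $P$, by finite sums of *simple* kernels. A simple kernel is a scalar function in $C_0(\mathbb R^3)$ times a rank-one operator built from phonon functions compactly supported in $x$. By (6.2), this approximation is uniform on the right of (6.3).

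For a simple kernel, $[b\beta]$ is tight. If the term has the left factor $d$, this factor cancels $\mathcal R$. Otherwise $\mathcal R$ either is cancelled by the entry $d$ of $Z$ or stands between weights, where it can be replaced by a uniformly continuous function of $Q$. So the right side of (6.3) is tight.

By induction, $1+KM$ has a bounded, uniformly continuous left inverse at level $\ell+1$. Hence $Z^{(1)}b\varphi_\nu$ is tight.

Let $g\in\mathfrak h$ be compactly supported in $x$. Then $b(g)$ is bounded relative to $G$ and commutes with $b$. So $b(g)\varphi_\nu$ and $b(g)d\varphi_\nu$ are precompact. Approximating by simple kernels again, we find that $M\xi_\nu$ is precompact, and that it tends to zero if $P=\infty$.

Since $\xi_\nu=-KM\xi_\nu+o(1)$, the limit $P$ is finite, and there is $\xi\ne0$ with
$$(1+KM)(P,E+i0)\xi=0.$$

*Step 2: zero flux.* Let $z=E+i\eta$ and $\varphi=-\mathcal RZ'M\xi$. By Hölder continuity there is $\theta>0$ with
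$$Z\varphi=\xi+O(\eta^\theta),\qquad D\varphi=Z'O(\eta^\theta),\qquad\|\varphi\|=O(\eta^{-1/2}).$$
Put $u=\Omega\varphi$. By (4.2) and the definition of $F$,
$$\hat Hu=-iJX^{-1}D\varphi,\qquad J^*u=Y\varphi-X^{-1}D\varphi .$$
For holomorphic families, $T^\dagger-T^*=O(\eta)$. Hence
$$\eta\langle u,Su\rangle=|\operatorname{Im}\langle u,\hat Hu\rangle|\le C\eta^\theta\big(1+\|Z'^*(X^*)^{-1}Y\varphi\|\big).$$

The vector $Z'^*\varphi$ is bounded, since $d^*d^{-1}$ is holomorphic by the division rule. By Proposition 4.3(4), Lemma 3.3 and (3.1),
$$\|((X^*)^{-1}Y-1)\varphi\|\le C_\sigma\|d\Gamma(\langle x\rangle^{-\sigma})\varphi\|\qquad(\sigma<\tfrac12).$$
The norm on the right is $O(1)$ for $\sigma>\frac12$ and $O(\eta^{-1/2})$ for $\sigma=0$. By interpolation it is $O(\eta^{-\theta/2})$ for $\sigma$ slightly below $\frac12$.

Thus $\eta\langle u,Su\rangle\to0$. Since $u=(z+C_0)Su+\hat Hu$, we get $\eta\|u\|^2\to0$, and then $\eta\|\varphi\|^2\to0$.

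*Step 3: the solution is square integrable.* The function $w(z)=d\varphi=-Z'M\xi$ is holomorphic in $z$. Since $w=D\varphi-\mathbf VM_2Z\varphi$, we have $w(E)=-\mathbf VM_2\xi$.

By Step 2, $\eta\|\mathcal R(z)w(E)\|^2\to0$. The shells of each level are disjoint, and $|\Delta_\alpha(Q,z)|\asymp|\Delta_\alpha(Q,E)-i\eta|$. So each $r_\alpha w(E)$ satisfies (2.3). Proposition 2.4 gives $w(E)=d(E)\varphi_0$ for some $\varphi_0\in\mathcal K_\ell$.

Consequently $\varphi=\varphi_0+\mathcal R\,O(\eta)$ stays bounded as $\eta\to0$. A weak limit $\varphi'$ satisfies $D\varphi'=0$ and $Z\varphi'=\xi$. Proposition 4.3(3) gives $Z\varphi'=0$, a contradiction. ∎

**Corollary 6.3.** Assume (A), and that neither $E$ nor $E-1$ is an eigenvalue of $H(P)$. For every neutral vector $\psi_0$ and non-real $z$ near $E$,
$$(H(P)-z)^{-1}\psi_0=\Omega\,\mathcal R\,G\zeta(z)+O(1),$$
where $\zeta(z)\in\mathcal K_0$ is continuous up to the real axis from either side.

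*Proof.* Let $u=\hat H^{-1}S\psi_0$ be the left side, and put $\varphi=Y^{-1}J^*u$. Then
$$u=AS\psi_0+\Omega\varphi,\qquad D\varphi=XJ^*AS\psi_0 .$$
By locality, the $m$-phonon component of the last vector is $V^{\otimes m}$ applied to a holomorphic function of $z$. The matrix $d_1(P,E)$ is invertible, because $E-1$ is not an eigenvalue. The proof of Lemma 6.1 therefore gives $D\varphi=Z'g$ with $g$ holomorphic in $z$.

Hence $(1+KM)Z\varphi=Kg$. By Proposition 6.2, $Z\varphi$ is continuous up to the real axis. Finally, $\varphi=\mathcal RZ'(g-MZ\varphi)$. ∎

## 7. Wave operators and completeness

Fix $P$. In this section $H$ stands for $H(P)$, and $Q=P-\sum k_i$.

### Proof of part 2

Write $\Pi_\alpha=(\lambda_\alpha+C_0)^jS_0^j\Pi_\alpha$. By Lemma 3.2, $\Pi_\alpha(Q)$ is smooth as a map into $D(N^{j/2})$ for every $j$. In particular, $I$ is bounded on the $n$-phonon functions $\Psi=\Pi_\alpha\Psi$ for which $Q$ lies in a compact part of the annulus.

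For a generator $\Psi$ of $\mathcal D$, put $\Psi_t=e^{-it(\lambda_\alpha(Q)+n)}\Psi$. The pull-through formula, applied in the form sense, shows that $I\Psi_t\in D(H)$ and
$$(HI-IH^{\rm as})\Psi_t=\sqrt n\,I\int v(k_1)\Psi_t(k_1,\cdot)\,dk_1 .$$
Since $\nabla\lambda_\alpha\ne0$, integration by parts in $k_1$ shows that the right side is $O(|t|^{-2})$. The limits therefore exist by Cook's method, and they intertwine the two evolutions.

The same integration by parts shows that the $n$ outer phonons of $\Psi_t$ are evanescent. Approximate the values of $\Psi$, in $L^2(\mathbb R^{3n};D(N^{n/2}))$, by finite-particle vectors over a finite-dimensional space $\mathfrak h_0\subset\mathfrak h$. As $|t|\to\infty$, the outer phonons may be projected onto $\mathfrak h_0^\perp$ at no cost. On such vectors $I$ preserves inner products, also between different $n$. Hence $W^\pm$ is isometric.

The operator $H^{\rm as}$ is absolutely continuous, because $\nabla\lambda_\alpha\ne0$. So $\operatorname{Ran}W^\pm$ is a reducing subspace contained in $\mathcal F_{\rm ac}(H)$. ∎

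### Proof of part 3

We treat $W^+$. The proof for $W^-$ uses the lower half-plane.

By part 1, the hypotheses of Corollary 6.3 hold for all $E$ outside a countable set. Fix such an $E$, and a small compact interval $\mathcal I$ around it containing no eigenvalue. It suffices to prove that
$$\psi=1_{\mathcal I}(H)\psi,\quad\psi\perp\operatorname{Ran}W^+\quad\Longrightarrow\quad\psi=0 .$$
Indeed, the spectral measure of any vector orthogonal to $\operatorname{Ran}W^+$ is then carried by a countable set.

Let $z=\lambda+i\eta$ and let $\psi_0$ be neutral. By the spectral theorem,
$$\langle\psi,\psi_0\rangle=\lim_{\eta\downarrow0}\frac\eta\pi\int_{\mathcal I}\big\langle(H-z)^{-1}\psi,(H-z)^{-1}\psi_0\big\rangle\,d\lambda.\tag{7.1}$$
By Lemma 3.2, $(N+1)^{\ell_*}1_{\mathcal I}(H)$ is bounded. In the second factor of (7.1) we may therefore neglect errors that are $o(\eta^{-1/2})$ in the norm $\|(N+1)^{-\ell_*}\cdot\|$, uniformly in $\lambda$. All errors below are measured in this norm.

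By Corollary 6.3 and Lemma 4.2, the second factor is, up to $O(1)$, a finite sum of vectors $\Omega\varphi$ with
$$\varphi=r_\alpha\Delta_\alpha^{-1}\pi_nG\zeta(z),\qquad n\ge1 .$$
Here $\|\varphi\|=O(\eta^{-1/2})$ and $\|G\varphi\|=O(1)$, so $\eta^{1/2}\varphi$ is evanescent.

By (L2) for $\Omega^*$, the operator $\Omega b^\dagger-b^\dagger\Omega^{(1)}$ is the adjoint of a tight operator. Its contribution therefore vanishes in the limit on evanescent vectors. Write $\varphi=(n!)^{-1}(b^\dagger)^nb^n\varphi$ and commute the $n$ creation operators through $\Omega$. This gives
$$\Omega\varphi=I\,\Omega_n(Q,z)\varphi+o(\eta^{-1/2}).$$
We have also replaced $b^\dagger$ by $a^\dagger$. The difference consists of contractions with $f$, which are negligible for the same reason.

On the shell, $r_\alpha$ maps into $\ker d_n$, and $\Omega_n$ maps $\ker d_n$ into $\operatorname{Ran}\Pi_\alpha$. Near the shell, $\Delta_\alpha$ is a nonvanishing multiple of $\lambda_\alpha(Q)+n-z$. Hence
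$$\frac{\Omega_nr_\alpha}{\Delta_\alpha}(Q,z)=\frac{\Theta(Q,\lambda)}{\lambda_\alpha(Q)+n-z}+O(1),$$
where $\Theta=\Pi_\alpha\Theta$ is smooth and compactly supported in the annulus.

So the second factor of (7.1) may be replaced by a finite sum of terms
$$I(H^{\rm as}-z)^{-1}\Psi(\lambda),\qquad\Psi(\lambda)=\Theta(Q,\lambda)\,\pi_nG\zeta(\lambda+i0).$$
The functions $\Theta$ and $\zeta$ are continuous in $\lambda$, and $\|\Delta_\alpha^{-1}G\|\le C\eta^{-1/2}$. We may thus replace $\Psi(\lambda)$ by a step function, with an error in (7.1) that is arbitrarily small, uniformly in $\eta$.

Consider one step, with constant value $\Psi$ on an interval $\mathcal I'$, and put $\Psi'=1_{\mathcal I'}(H^{\rm as})\Psi$. By the spectral theorem and Plancherel's formula, its contribution to (7.1) is
$$\lim_{\eta\downarrow0}2\eta\int_0^\infty e^{-2\eta t}\big\langle\psi,e^{itH}Ie^{-itH^{\rm as}}\Psi'\big\rangle\,dt=\langle\psi,W^+\Psi'\rangle=0 .$$
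Hence $\langle\psi,\psi_0\rangle=0$ for all neutral $\psi_0$. These vectors are dense, so $\psi=0$. ∎
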